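\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}

\title{Depth-three circuits for the determinant of a generic matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\C}{\mathbb C}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}
\maketitle

\begin{abstract}
We show that in characteristic zero every depth-three arithmetic circuit for the determinant of a generic $n\times n$ matrix has size $2^{\Omega(\sqrt n)}$. No homogeneity or fan-in restriction is imposed. This matches the circuits of A.~Gupta, P.~Kamath, N.~Kayal and R.~Saptharishi up to a factor $\log n$ in the exponent. More generally, if each product involves at most $D\le 2^{c\sqrt n}$ affine forms, then $2^{\Omega(n/\log D)}$ products are needed. The proof lets a specialization of the determinant act by differentiation and multiplication, and estimates the Hilbert series of its image.
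\end{abstract}

\section{Introduction}\label{intro}

How large must an expression of the determinant as a sum of products of affine forms be? Over a fixed finite field, D.~Grigoriev and M.~Karpinski \cite{GK} proved the lower bound $2^{\Omega(n)}$ for the $n\times n$ determinant ${\det}_n$. In characteristic zero, Gupta, Kamath, Kayal and Saptharishi \cite{GKKS2} found expressions of size $2^{O(\sqrt n\log n)}$. Our main result is a lower bound of $2^{\Omega(\sqrt n)}$ in characteristic zero (Theorem \ref{thm:main}). The depth-three complexity of the determinant is therefore $\exp(n^{1/2+o(1)})$ (Corollary \ref{cor:main}).

A.~Shpilka and A.~Wigderson \cite{SW} proved the bound $\Omega(n^4/\log n)$ for this problem, and N.~Limaye, S.~Srinivasan and S.~Tavenas \cite{LST} proved the first superpolynomial bound. The best earlier bound we know of is $2^{\Omega(n^{1/4}\log n)}$, which follows from the recent theorem \cite{OAI} on iterated matrix multiplication. We compare these bounds in Section \ref{sec:compare}.

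The general plan of our proof is due to others. Dividing the variables into two groups of slightly different weights is the method of \cite{LST}; see also \cite{AGKST}. Measures that combine differentiation and multiplication begin with the shifted partial derivatives of \cite{Ka}, which were applied to ideals of minors in \cite{GKKS1}. As far as we know, the use of operators differentiating in one group and multiplying in the other, in order to reach large degree, is due to \cite{OAI}. The difficulty here is that the hard polynomial must be a determinant whose size is \emph{linear} in its degree. Our contribution is a sufficiently precise estimate for such a polynomial. In Section \ref{sec:minors} we bound certain multiplicities using the theorems of Kostant and Bott. In Section \ref{sec:hilbert} we sum these bounds, and in Section \ref{sec:circuits} we apply the result to circuits.

\begin{defi}
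A \emph{depth-three circuit of type $(s,D)$} for a polynomial $P$ is an identity
\[
P=\sum_{i=1}^s c_i\prod_{j=1}^D L_{ij}^{\,e_{ij}},
\]
where the $c_i$ are scalars, the $L_{ij}$ have degree at most one, and the $e_{ij}$ are arbitrary nonnegative integers.
\end{defi}

A $\Sigma\Pi\Sigma$ circuit with $S$ gates gives such an identity with $s,D\le S$. In characteristic zero its finitely many coefficients generate a field that embeds in $\C$, so we work over $\C$ throughout.

\begin{Notation}
We fix $B=10^6$ and an integer $\gamma\ge1000$, which will be chosen in Section \ref{sec:circuits}. Let $q$ and $\kappa$ be positive integers with
\begin{equation}\label{eq:range}
\sqrt q\le\kappa\le \frac{q}{180B\gamma}.
\end{equation}
We put
\begin{gather*}
p=q+\kappa,\qquad b=Bq,\qquad N=\gamma b,\qquad g=18B\gamma\kappa=\frac{18\kappa N}{q},\\
\eta=\frac{6g}{b}=\frac{108\gamma\kappa}{q},\qquad x=\frac1\gamma,\qquad x'=xe^{-\eta}.
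\end{gather*}
Then $10g\le q$ and $\eta<1/100$. An \emph{absolute} constant is one that does not depend on $\gamma$, $q$ or $\kappa$.
\end{Notation}

\begin{defi}\label{def:f}
Let $Y=(y_{vi})$, $Z=(z_{jv})$ and $H=(h_{ai})$ be generic matrices of sizes $N\times p$, $q\times N$ and $\kappa\times10g$. Let $\widetilde H=(H\;\;0)$ have $p$ columns. We set
\[
G=ZY,\qquad f=\det\begin{pmatrix}G\\ \widetilde H\end{pmatrix}.
\]
For a subset $T\subset\{1,\dots,p\}$ with $|T|=\kappa$, let $\Delta_T$ be the maximal minor of $G$ that omits the columns in $T$. Let $I_m$ be the ideal generated by the $\Delta_T$ with $T\subset\{1,\dots,m\}$, and let $I=I_p$.
\end{defi}

\begin{lem}\label{lem:projection}
Let $n\ge N+p$. If ${\det}_n$ has a depth-three circuit of type $(s,D)$, then so does $f$.
\end{lem}
\begin{proof}
Taking a Schur complement gives
\[
f=\det\begin{pmatrix}\mathrm{Id}_N&-Y\\ Z&0\\ 0&\widetilde H\end{pmatrix}.
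\]
Pad this matrix with an identity block, and substitute its entries into the circuit.
\end{proof}

Let $E$, $F$ and $V$ be vector spaces of dimensions $p$, $q$ and $N$, and let
\[
M=\Sym\big((E\oplus F)\otimes V\big)=\C[u_{iv},w_{jv}].
\]
We make $M$ a module over $\C[Y,Z]$ by letting $y_{vi}$ act as $\partial/\partial u_{iv}$ and $z_{jv}$ as multiplication by $w_{jv}$. The entries of $G$ then act as the polarization operators
\[
G_{ji}=\sum_{v=1}^N w_{jv}\frac{\partial}{\partial u_{iv}}.
\]
These span the abelian subalgebra $\Hom(E,F)$ of $\mathfrak{gl}(E\oplus F)$, and they preserve the total degree of $M$.

\section{The action of the maximal minors}\label{sec:minors}

In this section we bound the multiplicities of $GL(E)\times GL(F)$ in $IM$ from below. Section \ref{sec:classical} states the two classical theorems we need. Section \ref{sec:mult} reduces the bound to an alternating sum, and then estimates that sum.

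\subsection{The theorems of Kostant and Bott}\label{sec:classical}

\begin{Notation}
We write $S_\lambda$ for a Schur functor, $s_\lambda$ for a Schur polynomial, and $\dim_n\lambda=\dim S_\lambda\C^n$. The \emph{particles} of a dominant weight $\lambda$ of $GL_n$ are the distinct integers $\lambda_i+n-i$, for $1\le i\le n$. The Cauchy formula gives
\[
M=\bigoplus_{\lambda,\mu}S_\lambda E\otimes S_\mu F\otimes S_\lambda V\otimes S_\mu V.
\]
\end{Notation}

\begin{thm}[Kostant \cite{Kos}]\label{thm:kostant}
Let $H_j$ be the $j$-th Koszul homology of $\Hom(A,A')$ acting on $S_\tau(A\oplus A')$, regarded as a representation of $GL(A)\times GL(A')$.

(a) If $\dim A=p$ and $\dim A'=1$, then $H_j=S_\alpha A\otimes A'^{\otimes e}$ for $0\le j\le p$, where
\[
e=\tau_{p+1-j}+j,\qquad \alpha=(\tau_1,\dots,\tau_{p-j},\tau_{p+2-j}-1,\dots,\tau_{p+1}-1).
\]
In particular, $j=\#\{r:\alpha_r+p+1-r<e\}$.

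(b) If $\dim A=1$ and $\dim A'=q$, then $H_j=A^{\otimes(r-q)}\otimes S_\mu A'$ for $0\le j\le q$. Here $r$ is the $(j+1)$-st particle of $\tau$, and the other $q$ particles of $\tau$ are those of $\mu$.
\end{thm}

\begin{thm}[Bott \cite{Bo}; see \cite{We}, Section 4.1]\label{thm:bott}
Let $\dim A=n$.

(a) Let $\mathcal L\subset A$ be the tautological line on the space of lines in $A$. If $S_\beta A$ occurs in $H^i(S_\sigma(A/\mathcal L)\otimes\mathcal L^{e})$, then $e=\beta_{n-i}+i$.

(b) Let $\mathcal A'\subset A$ be the tautological hyperplane on the space of hyperplanes in $A$. The bundle $(A/\mathcal A')^{e}\otimes S_\sigma\mathcal A'$ has no cohomology if $e+n-1$ is a particle of $\sigma$. Otherwise its total cohomology is $S_\lambda A$, where the particles of $\lambda$ are $e+n-1$ and those of $\sigma$.
\end{thm}

\subsection{Multiplicities in the image}\label{sec:mult}

Fix partitions $\lambda$ and $\mu$ with at most $p$ and $q$ parts. Let $a_i$ be the sum of $\dim_N\nu$ over all $\nu$ obtained from $\lambda$ by removing a vertical strip of size $i$. Let $b_j$ be the sum of $\dim_N\nu$ over all $\nu$ obtained from $\mu$ by removing a horizontal strip of size $j$. Put
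\[
\chi(\lambda,\mu)=\sum_{j=0}^\kappa(-1)^ja_{\kappa-j}b_j.
\]

\begin{lem}\label{lem:exact}
Suppose that $\lambda_{k+\kappa}>\mu_k$ for $1\le k\le q$. Then $S_{\lambda-1^p}E\otimes S_{\mu+1^q}F$ has multiplicity at least $\chi(\lambda,\mu)$ in $IM$.
\end{lem}
\begin{proof}
We use the geometric construction of the Eagon--Northcott complex (\cite{We}, Chapter 6). On the space of lines $\mathcal L\subset F$, take the Koszul complex $\mathcal K$ of $\Hom(E,\mathcal L)$ acting on $M$. Its term in degree $-j$ is $\Lambda^jE^*\otimes\mathcal L^j\otimes M$. It is a direct sum, over the total degrees of $M$, of complexes of equivariant vector bundles.

The only cohomology groups of its terms are $M$ and
\[
C_j=\Lambda^{q+j}E^*\otimes H^{q-1}(\mathcal L^{q+j})\otimes M
=(\det E)^{-1}\otimes\det F\otimes\Lambda^{\kappa-j}E\otimes S^jF\otimes M,
\]
for $0\le j\le\kappa$. The first hypercohomology spectral sequence thus gives a complex
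\begin{equation}\label{eq:EN}
0\to C_\kappa\to\cdots\to C_0\xrightarrow{\ \partial\ }M,
\end{equation}
whose homology at $C_j$ is $\mathbb H^{-1-j}(\mathcal K)$.

The map $\partial$ is natural in the module $M$ over $R=\Sym(E^*\otimes F)$. For the module $R$ itself it is equivariant, and the only copy of $\Lambda^qE^*\otimes\det F$ in $R$ is spanned by the maximal minors. Hence $\partial C_0\subset IM$. By Pieri's rule, our representation has multiplicity $a_{\kappa-j}b_j$ in $C_j$. It remains to show that it does not occur in $\mathbb H^r(\mathcal K)$ for $r<0$.

Suppose that it occurs in $H^i(\mathcal H_j)$, where $\mathcal H_j$ is the homology bundle of $\mathcal K$ in degree $-j$. Filter $\mathcal H_j$ by irreducible equivariant bundles. Then it occurs in the $i$-th cohomology of some constituent $S_{\lambda-1^p}E\otimes S_\sigma(F/\mathcal L)\otimes\mathcal L^e$. Put $k=q-i$. Theorems \ref{thm:bott}(a) and \ref{thm:kostant}(a) give
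\[
e=\mu_k+1+q-k,\qquad j=\#\{r:\lambda_r+p-r<e\}.
\]
By hypothesis, $\lambda_r+p-r\ge e$ for $r\le k+\kappa$. So $j\le p-k-\kappa=i$. The second spectral sequence now shows that the representation occurs only in degrees $i-j\ge0$.
\end{proof}

\begin{remark}
For a square matrix $G$, the same proof shows that $\det G$ embeds $S_\lambda V\otimes S_\mu V$ in $S_{\lambda-1^q}V\otimes S_{\mu+1^q}V$ when $\lambda_k>\mu_k$ for all $k$. The resulting inequality of characters is a case of a theorem of T.~Lam, A.~Postnikov and P.~Pylyavskyy \cite{LPP}.
\end{remark}

\begin{lem}\label{lem:formula}
Put $L=N-q$ and $\xi_r=\lambda_r+N-r+\kappa$ for $r\le p$. Put $\pi_k=\mu_k+N+1-k$ for $k\le q$, and $\pi_{q+1}=L$. Let
\[
\Phi(t)=\prod_{r=1}^p\frac{\xi_r-t}{\xi_r-\kappa}\ \prod_{k=1}^{q+1}\frac{\pi_k}{\pi_k-t}.
\]
Then
\[
\frac{\chi(\lambda,\mu)}{\dim_N\lambda\,\dim_N\mu}=\binom{L-1}{\kappa}\sum_{j=0}^\kappa(-1)^{\kappa-j}\binom\kappa j\Phi(j).
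\]
\end{lem}
\begin{proof}
Consider the $GL_N$ weights $\nu\langle k\rangle=(\nu,0,\dots,0,-k)$ and $\nu[j]=(\nu,0,\dots,0,-1,\dots,-1)$, the latter with $j$ entries $-1$. For $\nu$ with at most $p$ parts, Pieri's rules for tensoring with $S^kV^*$ and $\Lambda^jV^*$ give, modulo $t^{\kappa+1}$,
\begin{align*}
(1-t)^{-N}\dim_N\nu&=\sum_{\nu/\nu'\text{ horizontal}}t^{|\nu/\nu'|}\sum_kt^k\dim_N\nu'\langle k\rangle,\\
(1+t)^{N}\dim_N\nu&=\sum_{\nu/\nu'\text{ vertical}}t^{|\nu/\nu'|}\sum_jt^j\dim_N\nu'[j].
\end{align*}
Removing horizontal strips with weight $t$ per box, and removing vertical strips with weight $-t$ per box, are inverse operators. Inverting the two identities gives the following cases of Koike's formula \cite{Koi}, again modulo $t^{\kappa+1}$:
\begin{align*}
\sum_ia_it^i&=(1+t)^N\sum_k(-t)^k\dim_N\lambda\langle k\rangle,\\
\sum_jb_j(-t)^j&=(1+t)^{-N}\sum_jt^j\dim_N\mu[j].
\end{align*}
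Multiplying them, we get $\chi(\lambda,\mu)=\sum_j(-1)^{\kappa-j}\dim_N\lambda\langle\kappa-j\rangle\,\dim_N\mu[j]$. By Weyl's dimension formula,
\[
\frac{\dim_N\lambda\langle\kappa-j\rangle}{\dim_N\lambda}=\binom{L-1-j}{\kappa-j}\prod_{r=1}^p\frac{\xi_r-j}{\xi_r-\kappa},
\qquad
\frac{\dim_N\mu[j]}{\dim_N\mu}=\binom Lj\prod_{k=1}^q\frac{\pi_k}{\pi_k-j}.
\]
Finally, $\binom{L-1-j}{\kappa-j}\binom Lj=\binom{L-1}\kappa\binom\kappa j\frac L{L-j}$.
\end{proof}

\begin{defi}
The pair $(\lambda,\mu)$ is \emph{good} if $\lambda_1\le N/2$ and $\lambda_{k+\kappa}\ge\mu_k+g/2$ for $1\le k\le q$.
\end{defi}

\begin{prop}\label{prop:mult}
If $(\lambda,\mu)$ is good, then $S_{\lambda-1^p}E\otimes S_{\mu+1^q}F$ has multiplicity at least $2^{-\kappa}\dim_N\lambda\,\dim_N\mu$ in $IM$.
\end{prop}
\begin{proof}
For $|t|<L$ we have
\[
\Phi(t)=\Phi(0)\exp\Big(\sum_{a\ge1}\frac{c_at^a}{a}\Big),\qquad c_a=\sum_k\pi_k^{-a}-\sum_r\xi_r^{-a},\qquad\Phi(0)\ge1.
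\]
For $k\le q$, goodness gives $\xi_{k+\kappa}\le2N$ and $\xi_{k+\kappa}-\pi_k\ge g/2-1\ge8\kappa N/q$. Also $\xi_r\ge N$ for $r\le\kappa$. Pairing $\pi_k$ with $\xi_{k+\kappa}$, we obtain
\[
c_1\ge\frac{8\kappa N}{4N^2}-\frac\kappa N=\frac\kappa N.
\]
Let $\theta=1/\xi_\kappa$. For $k\le q$ and $r\le\kappa$ we have
\[
\pi_k^{-a}-\xi_{k+\kappa}^{-a}\ge\theta^{a-1}(\pi_k^{-1}-\xi_{k+\kappa}^{-1}),\qquad
L^{-a}\ge\theta^{a-1}L^{-1},\qquad
\xi_r^{-a}\le\theta^{a-1}\xi_r^{-1}.
\]
So $c_a\ge\theta^{a-1}c_1>0$ for every $a$. Each Taylor coefficient of $\Phi$ is therefore at least that of $e^{c_1t}$.

The alternating sum in Lemma \ref{lem:formula} is a $\kappa$-th finite difference, so it equals $\Phi^{(\kappa)}(t)$ for some $t\in[0,\kappa]$. It is thus at least $(\kappa/N)^\kappa$. Since $\binom{L-1}\kappa\ge(N/2\kappa)^\kappa$, the result follows from Lemma \ref{lem:exact}.
\end{proof}

\section{The Hilbert series of the image}\label{sec:hilbert}

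In this section we estimate the Hilbert series of $I_{10g}M$ at one point. After some facts on random partitions in Section \ref{sec:random}, we treat $IM$ in Section \ref{sec:all}. In Section \ref{sec:few} we show that little is lost in passing from $I$ to $I_{10g}$.

\begin{defi}
Give $u_{iv}$ the weight $16x$ for $i\le\kappa$ and the weight $x$ for $i>\kappa$. Give $w_{jv}$ the weight $x'$. Grade $M$ by the degrees in these three groups of variables. For a graded subquotient $U$ of a finite sum of copies of $M$, let $\mathrm{HS}(U)$ be its Hilbert series evaluated at $(16x,x,x')$. We set
\[
\rho(U)=\mathrm{HS}(U)/\mathrm{HS}(M).
\]
\end{defi}

Let $\mathbf a=(16x,\dots,16x,x,\dots,x)$, with $\kappa$ entries $16x$ and $q$ entries $x$. If $U\subset M$ is a subrepresentation of $GL(E)\times GL(F)$, then $\mathrm{HS}(U)$ is its character at $(\mathbf a;x',\dots,x')$.

\subsection{Random partitions}\label{sec:random}

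Let $\Pi(n,N,c)$ be the probability measure
\[
(1-c)^{nN}c^{|\lambda|}\dim_n\lambda\,\dim_N\lambda
\]
on partitions with at most $n\le N$ parts. In terms of the particles $l_1>\dots>l_n\ge0$, it is proportional to
\[
\prod_{i<j}(l_i-l_j)^2\prod_i\omega(l_i),\qquad \omega(l)=(1-c)^\beta\binom{l+\beta-1}{l}c^l,\qquad\beta=N-n+1.
\]
This is the Meixner ensemble \cite{Jo}. The probability that $l$ is a particle is $K(l)=\omega(l)\sum_{k<n}P_k(l)^2$, where the $P_k$ are the orthonormal polynomials of $\omega$. In particular, $\sum_lK(l)=n$.

\begin{lem}\label{lem:tails}
Suppose that $c\le1/50$ and $Nc\ge2\cdot10^5n$. Then
\[
\sum_{l\notin[Nc/2,\,2Nc]}K(l)\,e^{l/100}\le e^{-Nc/10}.
\]
\end{lem}
\begin{proof}
Up to sign, $P_k(l)$ is $\big(c^kk!/(\beta)_k\big)^{1/2}$ times the coefficient of $t^k$ in $(1-t/c)^l(1-t)^{-l-\beta}$, where $(\beta)_k$ is the rising factorial (\cite{KLS}, Section 9.10). Let $\theta=1/400$. Cauchy's estimate on the circle $|t|=\theta c$ gives
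\[
P_k(l)^2\le\Big(\frac{k}{\theta^2\beta c}\Big)^ke^{4\theta(l+Nc)}.
\]
Since $\beta\ge0.99N$, it follows that $K(l)\le n\,\omega(l)\,e^{(l+Nc)/100}$.

The generating function of $\omega$ is $\big((1-c)/(1-ct)\big)^\beta$. So $\sum_l2^l\omega(l)\le e^{1.042Nc}$ and $\sum_l2^{-l}\omega(l)\le e^{-0.495Nc}$. Markov's inequality now gives
\[
\sum_{l>2Nc}\omega(l)e^{l/50}\le e^{-0.3Nc},\qquad\sum_{l<Nc/2}\omega(l)e^{l/50}\le e^{-0.13Nc}.
\]
The sum in the lemma is therefore at most $2ne^{-0.12Nc}\le e^{-Nc/10}$.
\end{proof}

We order integer vectors coordinatewise. For probability measures we write $P\succeq P'$ if every increasing event is at least as likely under $P$ as under $P'$.

\begin{thm}[Holley \cite{Ho}; Fortuin--Kasteleyn--Ginibre \cite{FKG}]\label{thm:FKG}
Let $P$ and $P'$ be probability measures on $\mathbb Z^n$ such that
\[
P(l\vee l')\,P'(l\wedge l')\ge P(l)\,P'(l')\quad\text{for all }l,l'.
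\]
Then $P\succeq P'$. If this inequality holds with $P'=P$, then nonnegative increasing functions are positively correlated under $P$.
\end{thm}

Zero values are allowed here \cite{AD}, and infinite supports are handled by restricting to boxes. The function $\prod_{i<j}(l_i-l_j)^2$ on strictly decreasing vectors is log-supermodular, because the logarithm is concave. So the second assertion applies to the particles of $\Pi(n,N,c)$, and also to their law conditioned to lie in an interval.

The next lemma is known (see \cite{KT}); we include a proof.

\begin{lem}\label{lem:monotone}
If $a_i\ge a_i'>0$ for all $i$, then $s_\lambda(a)/s_\lambda(a')$ is nondecreasing in $\lambda$.
\end{lem}
\begin{proof}
Write $s_\lambda(a)$ as a sum over the Gelfand--Tsetlin patterns with top row $\lambda$. Then $a_1\partial_{a_1}\log s_\lambda(a)$ is the expected bottom entry of a pattern. Patterns are closed under $\vee$ and $\wedge$, and the logarithm of the weight of a pattern is linear in its entries. By Theorem \ref{thm:FKG}, this expectation is nondecreasing in $\lambda$. By symmetry the same holds for every $a_i\partial_{a_i}\log s_\lambda(a)$. Now integrate from $a'$ to $a$.
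\end{proof}

\subsection{The ideal of all maximal minors}\label{sec:all}

Let $\mathbf P$ be the probability measure on partitions proportional to $s_\lambda(\mathbf a)\dim_N\lambda$. The role of the weights $16x$ is to move the first $\kappa$ rows of $\lambda$ away from the others.

\begin{lem}\label{lem:good}
Let $\lambda$ and $\mu$ be independent, with laws $\mathbf P$ and $\Pi(q,N,x')$. Then $(\lambda,\mu)$ is good with probability at least $2^{-\kappa-2}$.
\end{lem}
\begin{proof}
Let $l_1>\dots>l_p$ and $m_1>\dots>m_q$ be the particles of $\lambda$ and $\mu$. Note that $l_{k+\kappa}-m_k=\lambda_{k+\kappa}-\mu_k$.

\emph{Step 1: locating the particles.} Lemma \ref{lem:monotone} and Theorem \ref{thm:FKG} give
\[
\Pi(p,N,16x)\succeq\mathbf P\succeq\Pi(p,N,x).
\]
Expand $s_\lambda(\mathbf a)=\sum_\sigma s_\sigma(16x,\dots,16x)\,s_{\lambda/\sigma}(x,\dots,x)$. By the skew Cauchy identity, this couples $\lambda$ with a partition $\sigma\subset\lambda$ of law $\Pi(\kappa,N,16x)$. Since $Nx=b$, Lemma \ref{lem:tails} shows that the event
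\begin{equation}\label{eq:event}
l_1\le32b,\qquad l_\kappa\ge8b,\qquad l_p\ge b/2
\end{equation}
has probability at least $1/2$. On this event $\lambda_1\le N/2$. Likewise, all the $m_k$ lie in $[b/3,2b]$ with probability at least $1/2$. Let $P_0$ be the law of $m$ conditioned on this.

\emph{Step 2: comparing the two laws.} Condition on \eqref{eq:event} and on the values $l_1,\dots,l_\kappa$. Let $P^*$ be the law of the last $q$ particles of $\lambda$. By Lemma \ref{lem:monotone}, it is a nondecreasing function times the squared Vandermonde product times the weights
\[
\omega^*(l)=\binom{l+N-p}{l}x^l\prod_{i\le\kappa}(l_i-l)^2,\qquad b/2\le l<l_\kappa.
\]
Let $P'$ be the translate of $P_0$ by $g$ in every coordinate. Its weights are
\[
\omega'(l)=\binom{l-g+N-q}{l-g}x'^{\,l-g},\qquad b/3+g\le l\le2b+g.
\]
Both endpoints of the first interval exceed the corresponding endpoints of the second. If $l$ and $l+1$ lie in both intervals, then
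\begin{align*}
\frac{\omega^*(l+1)\,\omega'(l)}{\omega^*(l)\,\omega'(l+1)}
&=e^\eta\,\frac{l+1+N-q-\kappa}{l+1+N-q-g}\Big(1-\frac g{l+1}\Big)\prod_{i\le\kappa}\Big(1-\frac1{l_i-l}\Big)^2\\
&\ge e^\eta\Big(1-\frac{2g}b\Big)\Big(1-\frac{2\kappa}{5b}\Big)\ge e^\eta\Big(1-\frac\eta2\Big)\ge1.
\end{align*}
Thus the hypothesis of Theorem \ref{thm:FKG} holds, and $P^*\succeq P'$.

\emph{Step 3: two independent copies.} Let $m$ and $m'$ be independent with law $P_0$. For each positive multiple $y\le2b$ of $g/2$, consider the event
\[
\#\{k:m'_k\ge y\}\ge\#\{k:m_k\ge y\}.
\]
By symmetry, each of these events has probability at least $1/2$. They are all increasing in $(m',-m)$. By \eqref{eq:range} there are at most $4b/g\le\kappa$ of them. So by Theorem \ref{thm:FKG} they hold simultaneously with probability at least $2^{-\kappa}$.

When they all hold, rounding $m_k$ down to a multiple of $g/2$ shows that $m'_k+g\ge m_k+g/2$ for every $k$. By Step 2, the inequalities $l_{k+\kappa}\ge m_k+g/2$ therefore hold with conditional probability at least $2^{-\kappa}$. Removing the two conditions of Step 1 costs a factor of at most $4$.
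\end{proof}

\begin{cor}\label{cor:all}
We have $\rho(IM)\ge\frac14(\gamma/64)^\kappa e^{-\eta q}$.
\end{cor}
\begin{proof}
The character of $S_{\lambda-1^p}E\otimes S_{\mu+1^q}F$ at $(\mathbf a;x',\dots,x')$ is that of $S_\lambda E\otimes S_\mu F$ multiplied by
\[
(16x)^{-\kappa}(x'/x)^q=(\gamma/16)^\kappa e^{-\eta q}.
\]
Sum Proposition \ref{prop:mult} over the good pairs, and apply Lemma \ref{lem:good}.
\end{proof}

\subsection{Reducing the number of generators}\label{sec:few}

For $\kappa\le m<p$, let $Q_m$ be the cokernel of the map
\[
M^{q}\to M^{p-m},\qquad (v_j)_j\mapsto\Big(\sum_jG_{ji}v_j\Big)_{i>m}.
\]
It carries the grading of $M^{p-m}$.

\begin{lem}\label{lem:coker}
We have $\rho(Q_m)\le\sqrt\gamma\,(q+1)\,e^{6g}\,10^{\kappa-m}$.
\end{lem}
\begin{proof}
Put $k=p-m$ and $\delta=q-k=m-\kappa$. The variables $u_{iv}$ with $i\le m$ do not occur in the map, and their contribution cancels in $\rho$. So we may replace $M$ by $M_0=\Sym((E_0\oplus F)\otimes V)$, where $\dim E_0=k$ and all the remaining $u_{iv}$ have weight $x$.

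On the space of hyperplanes $\mathcal E'\subset E_0$, put $\mathcal Q=E_0/\mathcal E'$. Take the Koszul complex of $\Hom(\mathcal Q,F)$ acting on $M_0$, and twist it by $\mathcal Q$. Its term in degree $-j$ is $\Lambda^jF\otimes\mathcal Q^{1-j}\otimes M_0$. The first spectral sequence gives
\[
\mathbb H^0=\mathrm{coker}(F\otimes M_0\to E_0\otimes M_0)=Q_m.
\]
By the second spectral sequence, $Q_m$ is a subrepresentation of the sum of all cohomology groups of all irreducible constituents of the homology bundles.

We list these using Theorems \ref{thm:kostant}(b) and \ref{thm:bott}(b). After a splitting of $E_0$ at one point, $M_0$ is the sum of the spaces
\[
S_\sigma\mathcal E'\otimes S_\tau(\mathcal Q\oplus F)\otimes S_\sigma V\otimes S_\tau V,
\]
where $\sigma$ has $k-1$ particles and $\tau$ has $q+1$. Each particle $r$ of $\tau$ contributes at most one copy of $S_\lambda E_0\otimes S_\mu F\otimes S_\sigma V\otimes S_\tau V$. Here $\mu$ is obtained by deleting $r$ from $\tau$, and $\lambda$ by inserting the new particle $l=r-\delta$ into $\sigma$. Since $Q_m$ is a polynomial representation, only $l\ge0$ matters. The factor $E_0$ adds one power of $x$ to the character. Hence
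\begin{equation}\label{eq:AB}
\rho(Q_m)\le x^{-1}\sum_{r\ge\delta}A_1(r-\delta)A_2(r),
\end{equation}
where
\begin{align*}
A_1(l)&=(1-x)^{kN}\sum_{\lambda\ni l}x^{|\lambda|}\dim_k\lambda\,\dim_N\sigma,\\
A_2(r)&=(1-x')^{qN}\sum_{\tau\ni r}x'^{|\mu|}\dim_q\mu\,\dim_N\tau.
\end{align*}
These sums run over the partitions having the indicated particle.

If a partition $\alpha$ with $n$ particles is obtained from $\alpha'$ by inserting the particle $y$, then $|\alpha|=|\alpha'|+y-n+1$. For $N'\ge n$, Weyl's formula gives
\[
\frac{\dim_{N'}\alpha}{\dim_n\alpha}=\frac{(y+N'-n)!\,(n-1)!}{y!\,(N'-1)!}\cdot\frac{\dim_{N'-1}\alpha'}{\dim_{n-1}\alpha'}.
\]
Let $K_1$ and $K_2$ be the functions $K$ for $\Pi(k,N+1,x)$ and $\Pi(q+1,N,x')$. Put $a=r-q=l-k$. By the last identity, each summand of $A_1(l)$ is a constant depending on $l$ times the geometric mean of the probabilities of $\lambda$ under $\Pi(k,N+1,x)$ and of $\sigma$ under $\Pi(k-1,N,x)$. The same holds for $A_2(r)$, with $\Pi(q+1,N,x')$ and $\Pi(q,N-1,x')$. The Cauchy--Schwarz inequality gives
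\begin{align*}
A_1(l)^2&\le K_1(l)\,(1-x)^{N-k}x^{a+1}\frac{l!\,N!}{(a+N+1)!\,(k-1)!},\\
A_2(r)^2&\le K_2(r)\,(1-x')^{q-N}x'^{-a}\frac{(a+N-1)!\,q!}{r!\,(N-1)!}.
\end{align*}
We have $(1-x)^{N-k}\le(1-x')^{N-q}$. Also $Nk\le(a+N)(a+N+1)$, because $a\ge-q$. Therefore
\[
A_1(l)^2A_2(r)^2\le x\,K_1(l)K_2(r)\,e^{\eta r}\binom q\delta\Big/\binom r\delta.
\]
Applying Cauchy--Schwarz to \eqref{eq:AB}, with $\sum_lK_1(l)\le q$, we obtain
\[
\rho(Q_m)^2\le\gamma q\sum_{r\ge\delta}K_2(r)\,e^{\eta r}\binom q\delta\Big/\binom r\delta.
\]
For $r\in[b/3,2b]$ we have $e^{\eta r}\le e^{12g}$, and the ratio of binomial coefficients is at most $(q/r)^\delta\le100^{-\delta}$. These $r$ contribute at most $(q+1)e^{12g}100^{-\delta}$ to the sum. By Lemma \ref{lem:tails}, the other $r$ contribute at most $2^qe^{-0.099b}\le100^{-q}\le100^{-\delta}$. The lemma follows.
\end{proof}

\begin{thm}\label{thm:hilbert}
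We have $\rho(I_{10g}M)\ge(\gamma/512)^\kappa e^{-\eta q}$.
\end{thm}
\begin{proof}
Let $10g\le m<p$. The space $I_{m+1}M/I_mM$ is spanned by the images of the minors $\Delta_{T\cup\{m+1\}}$, where $T\subset\{1,\dots,m\}$ and $|T|=\kappa-1$. Fix such a $T$. Expanding a determinant with a repeated row gives
\[
\sum_{i\notin T}\pm\,G_{ji}\,\Delta_{T\cup\{i\}}=0\qquad(1\le j\le q),
\]
with signs independent of $j$. The terms with $i\le m$ lie in $I_m$. So the map
\[
M^{p-m}\to M/I_mM,\qquad(v_i)_{i>m}\mapsto\sum_{i>m}\pm\,\Delta_{T\cup\{i\}}v_i,
\]
factors through $Q_m$. It is homogeneous, and it multiplies weights by at most $(x'/x)^q=e^{-\eta q}$. There are at most $2^m$ choices of $T$, so
\[
\rho(I_{m+1}M/I_mM)\le2^me^{-\eta q}\rho(Q_m).
\]
By Lemma \ref{lem:coker} and the inequality $5^{10}>e^{16}$,
\[
e^{\eta q}\rho(IM/I_{10g}M)\le\sqrt\gamma\,(q+1)e^{6g}10^\kappa\sum_{m\ge10g}5^{-m}\le2\sqrt\gamma\,(q+1)10^\kappa e^{-10g}\le1.
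\]
The last step uses $q\le\kappa^2$ and $g=18B\gamma\kappa$. Now apply Corollary \ref{cor:all}, noting that $\frac14(\gamma/64)^\kappa-1\ge(\gamma/512)^\kappa$.
\end{proof}

\section{Application to depth-three circuits}\label{sec:circuits}

In Section \ref{sec:measure} we define a measure on polynomials that is large on $f$ and small on each product in a circuit. Section \ref{sec:main} contains the main theorem, and Section \ref{sec:compare} the comparison with earlier bounds.

\subsection{A submultiplicative measure}\label{sec:measure}

A polynomial $P\in\C[Y,H,Z]$ has \emph{bidegree} $(i,j)$ if it is homogeneous of degree $i$ in $(Y,H)$ and of degree $j$ in $Z$. We then put $\wt(P)=\gamma^{i-j}e^{-\eta j}$. The polynomial $f$ has bidegree $(q+\kappa,q)$, and we write $d=2q+\kappa$ for its degree.

\begin{defi}
Let $\|P\|$ be the infimum of $\sum_\nu\wt(P_\nu)$ over all finite families of bihomogeneous polynomials $P_\nu$ that generate an ideal containing $P$. Writing $P_{i,j}$ for the bihomogeneous components of $P$, we set
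\[
\Theta(P)=\sum_{i,j}\gamma^{(j-i)/2}\,\|P_{i,j}\|.
\]
\end{defi}

Taking sums and products of ideals shows that $\|\cdot\|$ is subadditive and submultiplicative. Hence so is $\Theta$. Neither changes under multiplication by a nonzero scalar. For bihomogeneous $P$, the ideals $(1)$ and $(P)$ give $\|P\|\le\min(1,\wt(P))$.

\begin{prop}\label{prop:lower}
There is an absolute constant $C_1$ such that $\Theta(f)\ge(\sqrt\gamma/C_1)^\kappa e^{-\eta q}$.
\end{prop}
\begin{proof}
Let $U'=(u'_{ai})$ be a new generic $\kappa\times10g$ matrix. Let $A$ be the span of $1$ and all the minors of $U'$. The derivatives of a minor span a space of smaller minors (see \cite{Sh}, Lemma 1.3). So $h_{ai}$ acts on $A$ as $\partial/\partial u'_{ai}$, and $M\otimes A$ is a module over $\C[Y,H,Z]$. Place the $u'_{ai}$ in the group of variables of weight $x$. Then
\[
\mathrm{HS}(A)=\sum_j\binom\kappa j\binom{10g}jx^j\le2^\kappa e^{10gx}=(2e^{180B})^\kappa.
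\]
Laplace expansion gives $f=\sum_T\pm\Delta_T\det H_T$, where $T$ runs over the $\kappa$-subsets of $\{1,\dots,10g\}$. So $f$ sends $v\otimes\det U'_T$ to $\pm\kappa!\,\Delta_Tv\otimes1$, and
\[
I_{10g}M\otimes1\subset f\cdot(M\otimes A).
\]

Suppose that $f$ lies in the ideal generated by bihomogeneous polynomials $P_\nu$. Split each $P_\nu$ according to its degree in the first $\kappa$ columns of $Y$. Since $f$ has degree at most $\kappa$ in these columns, it lies in the ideal generated by the pieces of degrees $0,\dots,\kappa$. Each piece acts homogeneously on $M\otimes A$ and multiplies weights by at most $\wt(P_\nu)$. Hence
\[
\rho(I_{10g}M)\le(\kappa+1)\,\mathrm{HS}(A)\sum_\nu\wt(P_\nu).
\]
Theorem \ref{thm:hilbert} now gives $\|f\|\ge(\gamma/C_1)^\kappa e^{-\eta q}$ with $C_1=2048e^{180B}$. Finally, $\Theta(f)=\gamma^{-\kappa/2}\|f\|$.
\end{proof}

\begin{lem}\label{lem:forms}
Let $P$ be a form of degree $k$.

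(a) If $k\le2/\eta$, then $\Theta(P)\le(1+9/\gamma)\,e^{-\eta k/2}$.

(b) If $P$ is a linear combination of at most $e^k$ powers of linear forms, then $\Theta(P)\le e^{-\eta k/2}$.
\end{lem}
\begin{proof}
A component of bidegree $(i,j)$ contributes at most $\gamma^{-|i-j|/2}$ to $\Theta(P)$, and at most $e^{-\eta k/2}$ if $i=j$. The difference $i-j$ has the parity of $k$. Summing geometric series, we get
\[
\Theta(P)\le e^{-\eta k/2}+3/\gamma\quad(k\text{ even}),\qquad\Theta(P)\le3/\sqrt\gamma\le e^{-2}\quad(k\text{ odd}).
\]
Part (a) follows, since there $e^{-\eta k/2}\ge1/e$. For (b), each power has $\Theta\le e^{-2k}$ by submultiplicativity, so $\Theta(P)\le e^{-k}$.
\end{proof}

The next proof homogenizes a product by Newton's identities, as in \cite{SW}.

\begin{prop}\label{prop:upper}
Let $P$ be the part of degree $d$ of a product $\prod_{j=1}^DL_j^{e_j}$ of affine forms, where $\ln D\le1/\eta$. Then $\Theta(P)\le e^{3000\kappa}e^{-\eta q}$.
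\end{prop}
\begin{proof}
Up to a scalar, the product equals
\[
\ell'_1\cdots\ell'_r\prod_j(1+\ell_j)^{e_j}=\ell'_1\cdots\ell'_r\,\exp\Big(\sum_{k\ge1}\frac{(-1)^{k-1}}kR_k\Big),\qquad R_k=\sum_je_j\ell_j^k,
\]
where the $\ell'_i$ and $\ell_j$ are linear forms. If $r>d$, then $P=0$. Otherwise $P$ is a linear combination of the products $\ell'_1\cdots\ell'_rR_{k_1}R_{k_2}\cdots$, one for each partition of $d-r$. Their number is at most $e^{3\sqrt d}\le e^{6\kappa}$.

Consider one such product. A factor $R_k$ with $k>1/\eta$ satisfies the hypothesis of Lemma \ref{lem:forms}(b), because $D\le e^k$. Multiply the other factors together greedily into blocks of degree at most $2/\eta$, all but one of which have degree at least $1/\eta$. There are at most $\eta d+1\le325\gamma\kappa$ blocks, and Lemma \ref{lem:forms}(a) applies to each. So the value of $\Theta$ on this product is at most
\[
(1+9/\gamma)^{325\gamma\kappa}e^{-\eta d/2}\le e^{2925\kappa}e^{-\eta q}.
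\]
Summing over the partitions completes the proof.
\end{proof}

\subsection{The lower bound}\label{sec:main}

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$, over every field of characteristic zero. If ${\det}_n$ has a depth-three circuit of type $(s,D)$ with $2\le D\le2^{c\sqrt n}$, then
\[
s\ge2^{cn/\log_2D}.
\]
\end{thm}
\begin{proof}
Fix an integer $\gamma\ge(2e^{3000}C_1)^2$. This is possible because $C_1$ does not depend on $\gamma$. Put
\[
q=\Big\lfloor\frac n{B\gamma+2}\Big\rfloor,\qquad t=\max(\ln D,\,2B),\qquad\kappa=\Big\lfloor\frac q{108\gamma t}\Big\rfloor.
\]
If $c$ is small enough and $n$ is large, then \eqref{eq:range} holds. Moreover $N+p\le n$ and $1/\eta\ge t\ge\ln D$.

By Lemma \ref{lem:projection}, $f$ has a circuit of type $(s,D)$. Take the part of degree $d$ of each of its products. Propositions \ref{prop:lower} and \ref{prop:upper} give
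\[
(\sqrt\gamma/C_1)^\kappa e^{-\eta q}\le\Theta(f)\le s\,e^{3000\kappa}e^{-\eta q}.
\]
So $s\ge2^\kappa$. After decreasing $c$ if necessary, we have $\kappa\ge cn/\log_2D$.
\end{proof}

\begin{thm}[Gupta--Kamath--Kayal--Saptharishi \cite{GKKS2}]\label{thm:upper}
Over $\mathbb Q$, the polynomial ${\det}_n$ has a $\Sigma\Pi\Sigma$ circuit of size $2^{O(\sqrt n\log n)}$.
\end{thm}

\begin{cor}\label{cor:main}
Over any field of characteristic zero, the least size $S(n)$ of a $\Sigma\Pi\Sigma$ circuit for ${\det}_n$ satisfies
\[
2^{\Omega(\sqrt n)}\le S(n)\le2^{O(\sqrt n\log n)}.
\]
\end{cor}
\begin{proof}
By Theorem \ref{thm:main}, a circuit of type $(s,D)$ with $D\ge2$ has either $D>2^{c\sqrt n}$ or $s\ge2^{\sqrt n}$. The upper bound is Theorem \ref{thm:upper}.
\end{proof}

The same lower bounds hold for the Pfaffian of a generic $2n\times2n$ skew-symmetric matrix, since it specializes to $\pm{\det}_n$.

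\subsection{Comparison with earlier bounds}\label{sec:compare}

\begin{remark}
The theorem of \cite{OAI} states that, in characteristic zero and for large $m$, a homogeneous $\Sigma\Pi\Sigma\Pi\Sigma$ circuit for an entry of a product of $m$ generic $m\times m$ matrices has at least $m^{\sqrt m/400}$ gates. Newton's identities turn a depth-three circuit of size $S$ for this polynomial into such a circuit of size $S^{O(1)}2^{O(\sqrt m)}$. The polynomial is a determinant of size $O(m^2)$. This gives the third row of Table \ref{table:bounds}.
\end{remark}

\begin{table}[h]
\centering
\caption{Depth-three circuits for ${\det}_n$ in characteristic zero}\label{table:bounds}
\medskip
\begin{tabular}{lll}
\hline
source & kind of bound & size\\
\hline
\cite{SW} & lower & $\Omega(n^4/\log n)$\\
\cite{LST} & lower & $n^{\Omega(\sqrt{\log n})}$\\
consequence of \cite{OAI} & lower & $2^{\Omega(n^{1/4}\log n)}$\\
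Corollary \ref{cor:main} & lower & $2^{\Omega(\sqrt n)}$\\
\cite{GKKS2} & upper & $2^{O(\sqrt n\log n)}$\\
\hline
\end{tabular}
\end{table}

\begin{remark}
The bound $2^{\Omega(\sqrt n)}$ of \cite{GKKS1} concerns homogeneous depth-four circuits with bottom fan-in $O(\sqrt n)$. It does not cover general depth-three circuits, because the forms $R_k$ in Proposition \ref{prop:upper} may have any degree up to $d$.
\end{remark}

\begin{remark}
When $D$ is polynomial in $n$, Theorem \ref{thm:main} gives $s\ge2^{\Omega(n/\log n)}$. We have not tried to optimize $c$, which is very small. We do not know whether the factor $\log n$ in Theorem \ref{thm:upper} is necessary. Our proof uses the $GL(E)\times GL(F)$ symmetry of minors, and it does not apply to the permanent.
\end{remark}

\end{document}
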